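\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\RR}{\mathcal R}
\newcommand{\h}{\hbar}
\newcommand{\IP}[1]{\langle #1\rangle}
\newcommand{\br}[1]{[\![#1]\!]}

\begin{document}
\title{\bf Generalized K\"ahler metrics as classical limits of non-commutative varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A^\h$ be a flat non-commutative deformation of the homogeneous
coordinate ring of a smooth projective variety $M$, such as a Sklyanin
algebra. We show that as $\h\to0$ and $k\h\to t$, the matrix algebras
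$\End(A^\h_k)$ converge to the algebra of functions on $M$. The geometry
appearing in the limit is the generalized K\"ahler structure given by the
flow construction of Hitchin and Gualtieri at time $t$, and its two
complex structures come from left and right multiplication. We then show
that every generalized K\"ahler structure in the same generalized K\"ahler
class is a limit of inner products on the spaces $A^\h_k$.
\end{abstract}

\section{Introduction}

A projective manifold with a positive Poisson line bundle suggests two
deformations. One makes its homogeneous coordinate ring non-commutative;
for $\mathbb CP^2$ this leads to the Sklyanin algebras~\cite{ATV}. The
other, due to Hitchin~\cite{H} for surfaces and to Gualtieri~\cite{G} in
general, deforms its K\"ahler form $\omega$ to the generalized K\"ahler
structure
\[
F_t=\int_0^t\varphi_s^*\omega\,ds,
\]
where $\varphi_s$ is the flow of a real, usually non-holomorphic, Poisson
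vector field. The last section of~\cite{G} raises the problem of relating
the two. It recovers the part of the ring which lives on the zero locus of
the Poisson structure, but for $\mathbb CP^2$ this part grows only linearly.

Our purpose is to prove that the second deformation is the classical limit
of the first. An inner product on $V=A^\h_1$ gives each graded piece
$A^\h_k$ an inner product, as a quotient of $V^{\otimes k}$. We let
$\h\to0$ and $k\to\infty$ together, with $k\h\to t$. Theorem~\ref{main}
says that $\End(A_k^\h)$ is then a quantization of $(M,F_t)$, with the
limiting norms, products, commutators and traces familiar from
Berezin--Toeplitz theory. Left and right multiplication converge to two
projective embeddings of $M$, and these induce the two complex structures
of the bi-Hermitian metric. The result is not perturbative in $t$: it
holds up to the first time at which $F_t$ degenerates.

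We then vary the inner product. Proposition~\ref{necessary} shows that a
symplectic form which is a limit of inner products must satisfy the
nonlinear brane equation of~\cite{G}. Conversely, by Theorem~\ref{tian},
every member of the generalized K\"ahler class of $F_t$ is such a limit.
This is a non-commutative counterpart of Tian's theorem~\cite{T} that
polarized K\"ahler metrics are limits of inner products on spaces of
sections.

For commutative rings the convergence of matrix algebras is due to
Bordemann, Meinrenken and Schlichenmaier~\cite{BMS}. We take the
commutative case, in the form given by the Toeplitz calculus
\cite{BdMG,EE}, as our initial condition. The closest non-commutative work
is that of Bischoff and Gualtieri~\cite{BG}, who use the Morita
equivalences of~\cite{BGZ} to construct the deformed ring from branes on a
toric variety. Quotient inner products are studied in operator theory
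\cite{Arv,SS}, and the limit $k\to\infty$ for a fixed algebra
in~\cite{And}. Our scaling resembles the Landau--Lifshitz limit of
deformed spin chains~\cite{Kr,FRT}, which served as a heuristic guide.

The proof rests on an exact Riccati equation for the commutators of the
multiplication operators with their adjoints. It follows from the Jacobi
identity, and the same computation with Poisson brackets gives the
evolution of $F_t^{-1}$. We show that the discrete solution follows the
continuous one in operator norm.

\section{Flat families and the flow construction}

Let $V$ be a Hermitian vector space with orthonormal basis
$z_0,\dots,z_m$. Let $M\subset\mathbb P(V^*)$ be a connected smooth variety
of dimension $n\ge1$, with complex structure $I$, whose ideal is generated
by quadrics. The last condition can always be arranged by a Veronese
embedding. The homogeneous coordinate ring is $T(V)/(\RR_0)$, where
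$\RR_0\subset V\otimes V$ is spanned by the commutators and the quadrics.

\begin{defn}
A \emph{flat family} is a family of algebras $A^\h=T(V)/(\RR_\h)$, where
$\RR_\h\subset V\otimes V$ depends smoothly on $\h\ge0$, such that for each
$k$ we have $\dim A^\h_k=\dim A^0_k$ once $\h$ is small enough, depending
on $k$.
\end{defn}

Fix a flat family. There are elements $p_{ab}=-p_{ba}$ of $V\otimes V$,
smooth in $\h$, with $[z_a,z_b]=\h\,p_{ab}$ in $A^\h$. At $\h=0$ they
define a $\mathbb C^*$-invariant holomorphic Poisson structure $\sigma$ on
the punctured cone $\hat M$ over $M$, which we normalize by
\[
p_{ab}(z)=\tfrac i4\,\sigma(dz_a,dz_b).
\]
Thus $M$ is Poisson and $\mathcal O(1)$ is a positive Poisson line bundle.
Put $Q=\mathrm{Im}\,\sigma$.

By a \emph{solution} we mean a closed real 2-form $F$ on $M$ satisfying
\begin{equation}\label{brane}
FI+I^*F+FQF=0.
\end{equation}
By~\cite[\S\S5--6]{G}, the tensor $J=I+QF$ is then a second complex
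structure. If $g=-\frac12F(I+J)$ is positive definite, then $(g,I,J)$ is
generalized K\"ahler, and all generalized K\"ahler structures of symplectic
type have this form. For a symplectic form $F$ we write $\pi=F^{-1}$ for
the inverse of $v\mapsto i_vF$, and $\{f,f'\}=\IP{\pi\,df,df'}$. Equation
\eqref{brane} then reads $I\pi+\pi I^*+Q=0$, that is,
\begin{equation}\label{20}
\pi^{2,0}=\sigma/4.
\end{equation}

A \emph{potential} is a smooth real function on $\hat M$ with
$\psi(\lambda z)=\psi(z)+a\log|\lambda|^2$ for some $a\in\mathbb R$. The
form $\omega_\psi=i\partial\bar\partial\psi$ and the vector field
$X_\psi=-\frac12Q(d\psi)$ descend to $M$. Since
$X_\psi^{1,0}=\frac i4\sigma(\partial\psi)$, we have
$\mathcal L_{X_\psi}I=Q\omega_\psi$, and of course
$\mathcal L_{X_\psi}Q=0$. Consider the equation
\begin{equation}\label{flow}
\dot F=\omega_\psi+\mathcal L_{X_\psi}F,
\end{equation}
where $\psi$ may depend on time. Along it, the left side $\mathcal N$ of
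\eqref{brane} obeys $\dot{\mathcal N}=\mathcal L_{X_\psi}\mathcal N$, so
solutions remain solutions.

For $\psi_0=\log|z|^2$ we write simply $\omega$ and $X$, and we let
$\varphi_s$ be the flow of $X$. Starting \eqref{flow} from zero gives the
construction of~\cite[\S7]{G}:
\begin{equation}\label{Fs}
F_s=\int_0^s\varphi_u^*\omega\,du,\qquad J_s=I+QF_s=\varphi_s^*I.
\end{equation}
Let $T\in(0,\infty]$ be the first positive time at which $F_s$ degenerates
somewhere. The interval $(0,T)$ contains the initial interval on which
$F_s$ is generalized K\"ahler.

\section{Ladders and classical limits}

\begin{defn}
A \emph{ladder} for $A^\h$ is a sequence of finite-dimensional Hilbert
spaces $H_0,H_1,\dots$ with operators $L_a:H_j\to H_{j+1}$, such that
$\sum_aL_aL_a^*=1$ on $H_j$ for $j\ge1$, and
\[
\RR_\h\otimes H_{j-1}\xrightarrow{\ D\ }V\otimes H_j
\xrightarrow{\ \mu\ }H_{j+1}
\]
is exact. Here $\mu(z_a\otimes u)=L_au$ and
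$D(f\otimes u)=\sum f^{ab}z_a\otimes L_bu$.
\end{defn}

An inner product on $A_k^\h$ generates an \emph{ascending ladder}. We take
$H_j=A^\h_{k+j}$, let $L_a$ be left multiplication by $z_a$, and give
$H_{j+1}$ the quotient inner product from $V\otimes H_j$. For $k=0$ this
yields the quotient inner products from $V^{\otimes j}$.

On any ladder define
\[
x_{ab}=L_aL_b^*,\qquad C_{ab}=[L_a^*,L_b],\qquad
\Phi(U)=\sum_cL_cUL_c^*.
\]
The map $\Phi:\End(H_{j-1})\to\End(H_j)$ is unital and completely positive.
We write $C_j$ for the self-adjoint matrix $(C_{ab})$ acting on
$V\otimes H_j$.

The functions $x_{ab}=z_a\bar z_b/|z|^2$ embed $M$ in the space of
Hermitian matrices. Fix a continuous linear way of extending smooth
functions on $M$ to compactly supported functions on this space, preserving
real functions. Define an operator on $H_j$ by Weyl's formula
\[
\Op(f)=\int\hat f(\xi)\,e^{i\IP{\xi,x}}\,d\xi .
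\]
Its norm is bounded by a $C^r$ norm of $f$. The same formula takes a
polynomial, cut off outside a large ball, to the corresponding symmetrized
product~\cite{An}. Error terms below are measured in operator norm.

\begin{defn}\label{limit}
A family of ladders, one for each small $\h>0$, has a symplectic form $F$
as its \emph{classical limit} if, for each sufficiently large fixed $j$,
we have $H_j\ne0$ and
\[
C_j=O(\h),\qquad [x_{ab},x_{ce}]=i\h\,\Op\{x_{ab},x_{ce}\}+o(\h)
\quad\text{on }H_j.
\]
A family of inner products on spaces $A^\h_{k(\h)}$ has classical limit $F$
if the ascending ladders which they generate do.
\end{defn}

An \emph{expression} is a finite sum of products of the operators $L_a$,
$L_a^*$ and $\Op(f)$, homogeneous for the grading. Its \emph{symbol} is the
function on the circle bundle $S=\{z\in\hat M:|z|=1\}$ obtained by
substituting $z_a$, $\bar z_a$ and $f$. Fix an integer $d$ which is large
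compared with the number of steps through which our expressions move in a
ladder. For $j>d$ put
\[
\delta_j=\h+\max_{j-d\le l<j}\|C_l\|.
\]

\begin{lemma}\label{calc}
The following hold, with constants depending on the expressions and on
$C^r$ norms of the functions, but not on the ladder.
\begin{enumerate}
\item[(a)] An expression with zero symbol, acting on $H_j$ or a nearby
space and passing through no space beyond $H_j$, is $O(\delta_j)$.
\item[(b)] $\Phi(\Op f)=\Op(f+\h Xf)+O(\delta_j^2)$ on $H_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) On the spaces concerned, the generators $L_a,L_a^*$ commute up to
$O(\delta_j)$. Hence the $x_{ab}$ commute with one another and with the
generators up to $O(\delta_j)$. By Duhamel's formula, $\Op$ is
multiplicative and commutes with the generators up to the same error.

An expression of positive degree may be reduced to degree zero by
multiplying on the left by operators $L_a^*$, and one of negative degree by
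multiplying on the right by operators $L_a$. It is recovered from these
products because $\sum L_aL_a^*=1$. An expression of degree zero can be
reordered into the Weyl quantization of a function vanishing on $M$. Such a
function is a combination, with smooth coefficients, of $\tr\,x-1$, the
$2\times2$ minors of $x$, and the polynomials $\sum_{a,b}f^{ab}x_{ac}x_{bc}$
for $f\in\RR_0$, together with their conjugates. Each of these is
$O(\delta_j)$ when evaluated on the operators.

(b) Let $u=1\otimes\IP{\xi,x}$ on $V\otimes H_{j-1}$ and $u'=\IP{\xi,x}$ on
$H_j$. Since $u\mu^*-\mu^*u'=O(\delta_j|\xi|)$, the off-diagonal blocks of
$u$ relative to the projection $\mu^*\mu$ have this size. They affect the
diagonal blocks of $e^{iu}$ only at second order, so
\[
\mu e^{iu}\mu^*=e^{i\mu u\mu^*}+O(\delta_j^2|\xi|^2).
\]
Regard $p_{ab}$ as a polynomial in the $L_a$, and put
$Y_b=\sum_cp_{cb}L_c^*$. Its symbol is $y_b=\sum_c\bar z_cp_{cb}=Xz_b$.
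Substituting $L_cL_a=L_aL_c+\h p_{ca}$ gives
\[
\Phi(x_{ab})=x_{ab}+\h(Y_aL_b^*+L_aY_b^*)+O(\h^2).
\]
So $\mu u\mu^*=u'+\h v+O(\h^2|\xi|)$, where $v$ has symbol $X\IP{\xi,x}$.
Therefore $\mu e^{iu}\mu^*=(1+i\h v)e^{iu'}+O(\delta_j^2(1+|\xi|)^2)$.
Integrate against $\hat f$ and apply (a).
\end{proof}

Taking square roots in (a), we see that a positive definite matrix of
functions quantizes to a uniformly positive operator when $\delta_j$ is
small. In the same way $\|\Op f\|\le\sup|f|+o(1)$ as $\delta_j\to0$.

\begin{prop}\label{necessary}
Suppose a family of ladders has classical limit $F$. Then on $H_j$, for
large fixed $j$ and all $f,f'\in C^\infty(M)$,
\begin{equation}\label{BT}
\begin{gathered}
\Op(f)\Op(f')=\Op(ff')+O(\h),\qquad \|\Op f\|\to\sup|f|,\\
[\Op f,\Op f']=i\h\,\Op\{f,f'\}+o(\h),\qquad
\frac{\tr\,\Op f}{\dim H_j}\to\frac{\int fF^n}{\int F^n}.
\end{gathered}
\end{equation}
Furthermore $F$ satisfies \eqref{brane}.
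\end{prop}
\begin{proof}
The product formula is Lemma~\ref{calc}(a). For commutators, use
\[
[e^{iu},e^{iv}]=-\int_0^1\!\!\int_0^1
e^{i\alpha u}e^{i\beta v}\,[u,v]\,e^{i(1-\beta)v}e^{i(1-\alpha)u}
\,d\alpha\,d\beta
\]
with $u,v$ linear in $x$. Replace $[u,v]$ by $i\h\Op\{u,v\}$, move this
past the exponentials at a cost $O(\h^2)$, and integrate. Any limit of the
normalized traces is now a probability measure annihilating all Poisson
brackets. It is therefore the normalized Liouville measure. This gives the
trace formula, and applying that formula to powers of $|f|^2$ gives the
lower bound on $\|\Op f\|$.

For the last assertion we use the identity
\begin{equation}\label{xx}
[x_{ab},x_{ce}]=L_aC_{bc}L_e^*-L_cC_{ea}L_b^*
+\h\,(p_{ac}L_b^*L_e^*+L_cL_ap_{eb}^*).
\end{equation}
Set $e=b$, multiply on the left by $x_{lb}$, and sum cyclically over
$(l,a,c)$. The terms containing $C$ contribute $O(\h^2)$, because
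$x_{lb}L_a-x_{ab}L_l=O(\h)$. In the limit we obtain
\[
i\sum_{\rm cyc}x_{lb}\{x_{ab},x_{cb}\}=\bar z_b^3\sum_{\rm cyc}z_lp_{ac}
\quad\text{on }S.
\]
Dividing by $x_{lb}^3$, this says that $\pi$ and $\sigma/4$ agree on the
affine coordinates $z_a/z_l$ and $z_c/z_l$, which is \eqref{20}.
\end{proof}

\section{The Riccati equation}

\subsection{Operators}

\begin{prop}\label{ric}
On $H_j$, for $j\ge2$ and $f\in\RR_\h$, we have
\begin{gather}
\sum_aL_aC_{ab}=-\h Y_b,\qquad
\sum_{a,b}\overline{f^{ab}}\,(C_{bc}L_a^*+L_b^*C_{ac})=0,\label{constraints}\\
\Phi(C_{ab})=C_{ab}+(C^2)_{ab}+\h\,[L_a^*,Y_b]
+\h\sum_cL_c\,[p_{ca}^*,L_b].\label{riccati}
\end{gather}
\end{prop}
\begin{proof}
The identities \eqref{constraints} are the commutators of a generator
$L_b$ or $L_c$ with the relations $\sum L_aL_a^*=1$ and
$\sum\overline{f^{ab}}L_b^*L_a^*=0$. Next,
$\Phi(C_{ab})-C_{ab}=\sum_cL_c[C_{ab},L_c^*]$. The Jacobi identity gives
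\[
[C_{ab},L_c^*]=\h\,[p_{ca}^*,L_b]-[L_a^*,C_{cb}].
\]
Finally, the Leibniz rule and the first identity in \eqref{constraints} give
\[
\sum_cL_c[L_a^*,C_{cb}]=-\h\,[L_a^*,Y_b]-\sum_cC_{ac}C_{cb}.\qedhere
\]
\end{proof}

If $C_{j-1}$ is small, equation \eqref{riccati} places the spectrum of
$C_j$ near $\{0,-1\}$. Flatness excludes the second root.

\begin{lemma}\label{gap}
If $\delta_j$ is small enough, then the nonzero singular values of
$D:\RR_\h\otimes H_{j-1}\to V\otimes H_j$ are bounded below by a positive
constant, and $C_j=O(\delta_j)$.
\end{lemma}
\begin{proof}
For $A^0$, the maps $\mu$ and $D$ begin a resolution of $\mathbb C$ by
finitely generated graded free modules. Let $D'$ be the next map. By
flatness, the kernel of $D$ on $\RR_\h\otimes A^\h$ has constant dimension
in the finitely many degrees of the generators, for small $\h$. So $D'$
extends continuously to small $\h$, as a matrix of polynomials in the $L_a$
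with $DD'=0$.

The resolution is locally split exact away from the vertex of the cone.
Hence $D^*D+D'D'^*$ has positive definite symbol, and is uniformly positive
on $\RR_\h\otimes H_{j-1}$. Since $D'^*$ vanishes on $(\ker D)^\perp$, the
first claim follows.

Write $C_j=P-W$, where $P=\mu^*\mu$ and $W_{ab}=L_bL_a^*$. By exactness,
$1-P$ is the orthogonal projection onto the image of $D$. Both $WD$ and
$W^2-W$ have zero symbol. Using the first claim, we get
$W(1-P)=O(\delta_j)$ and $W\le1+O(\delta_j)$. Thus
\[
W=PWP+O(\delta_j)\le P+O(\delta_j),
\]
which bounds $C_j$ from below. The upper bound follows from
\eqref{riccati}, since $C_j\le C_j+C_j^2\le\|C_{j-1}\|+O(\h)$.
\end{proof}

\subsection{Poisson brackets}

Let $\theta=-i\partial\psi_0|_S$, a connection form with $d\theta=\omega$.
Since $\sigma(\partial\psi_0,\partial\psi_0)=0$, the vector field $X$ on the
cone is tangent to $S$ and $\theta(X)=0$. Given a symplectic solution $F$,
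let $\hat\pi$ be the horizontal lift of $\pi$ to $S$ for the connection
$\theta_F=\theta+i_XF$. Then $\hat\pi(\theta)=-X$. Put
\[
\br{f,f'}=i\hat\pi(df,df'),\qquad \kappa_{ab}=\br{\bar z_a,z_b}.
\]
Then $\kappa=\kappa(F)$ is a Hermitian matrix of functions on $M$.

\begin{prop}\label{classical}
We have $\br{z_a,z_b}=p_{ab}$, and for $f\in\RR_0$,
\begin{equation}\label{cconstraints}
\sum_az_a\kappa_{ab}=-y_b,\qquad
\sum_{a,b}\overline{f^{ab}}(\kappa_{bc}\bar z_a+\bar z_b\kappa_{ac})=0.
\end{equation}
If $F$ evolves in a parameter $s$ by \eqref{flow} with $\psi=\psi_0$, then
\begin{equation}\label{criccati}
(X-\partial_s)\kappa_{ab}=(\kappa^2)_{ab}+\br{\bar z_a,y_b}
+\sum_cz_c\br{\bar p_{ca},z_b}.
\end{equation}
\end{prop}
\begin{proof}
The $(1,0)$-forms on the cone are spanned by $\partial\psi_0$ and the
$(1,0)$-forms $\gamma$ pulled back from $M$. On the latter, $\hat\pi$ agrees
with $\sigma/4$ by \eqref{20}. Also
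$\hat\pi(i\theta,\gamma)=-i\gamma(X)=\frac14\sigma(\partial\psi_0,\gamma)$.
This proves the first claim. We get \eqref{cconstraints} by bracketing with
$|z|^2=1$ and $\bar f=0$.

By \eqref{flow} we have $d\theta_F=\dot F$ on $S$. So
$\Omega=ds\wedge\theta_F+F$ is a symplectic form on the product of $S$ with
the time interval. On functions independent of $s$, its Poisson bracket is
given by $\hat\pi$. Hence $\br{\ ,\ }$ extends to a bracket satisfying the
Jacobi identity. We have $i_{\partial_s-X}\Omega=\theta$ and
$\sum z_c\,d\bar z_c=-i\theta$, so
\[
\sum_cz_c\br{\kappa_{ab},\bar z_c}=(X-\partial_s)\kappa_{ab}.
\]
The two displayed steps in the proof of Proposition~\ref{ric} now give
\eqref{criccati}.
\end{proof}

For the family \eqref{Fs}, the form $F_s/s$ is smooth and nondegenerate on
$[0,T)$, and equals $\omega$ at $s=0$. Consequently $s\kappa(F_s)$ is smooth
on $[0,T)$, and
\begin{equation}\label{Pi}
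s\,\kappa(F_s)=\Pi+O(s).
\end{equation}
Here $\Pi_{ab}=\sum_e\bar e_ae_b$, where $e$ runs over an orthonormal basis
of $T^{1,0}_z\hat M\cap z^\perp$. In other words, $\Pi$ is the orthogonal
projection onto the vectors $\xi$ satisfying
\begin{equation}\label{kernel}
\sum_az_a\xi_a=0,\qquad
\sum_{a,b}\overline{f^{ab}}(\bar z_a\xi_b+\bar z_b\xi_a)=0
\quad(f\in\RR_0).
\end{equation}

\subsection{Comparison}

Let $F(s)$, $0\le s\le t$, be solutions evolving by \eqref{flow} with
$\psi=\psi_0$. We consider two cases. Either $F(s)$ is symplectic
throughout, and we put $\epsilon=\h$. Or $F(s)=F_s$ and $t<T$, and we put
$\epsilon=1/j$. Given a ladder, define for $j\h\le t$
\[
B_j=\h\,\Op\big(\kappa(F(j\h))\big),\qquad E_j=C_j-B_j,\qquad e_j=\|E_j\|.
\]

\begin{lemma}\label{error}
If $\delta_{j+1}=O(\epsilon)$, then on $H_j$, for $f$ in a basis of $\RR_\h$,
\begin{gather}
E_j+B_jE_j+E_jB_j+E_j^2=\Phi(E_{j-1})+O(\h e_j+\h e_{j-1}+\epsilon^3),
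\label{E1}\\
\sum_aL_aE_{ab}=O(\epsilon^2),\qquad
\sum_{a,b}\overline{f^{ab}}(E_{bc}L_a^*+L_b^*E_{ac})=O(\epsilon^2).\label{E2}
\end{gather}
\end{lemma}
\begin{proof}
In both cases $\h=O(\epsilon)$, and near $s=j\h$ the function
$\h^{r+1}\partial_s^r\kappa$ is $O(\epsilon^{r+1})$ with all its derivatives
on $M$. By Lemma~\ref{calc} and Taylor's formula,
\[
\Phi(B_{j-1})=B_j+\h^2\Op\big((X-\partial_s)\kappa\big)+O(\epsilon^3),
\qquad B_j^2=\h^2\Op(\kappa^2)+O(\epsilon^3).
\]
Expand the last two terms of \eqref{riccati} by the Leibniz rule. Each
resulting term is $\h$ times a product of generators with one commutator of
generators. That commutator is $\h p$, $\h p^*$, or an entry of $C_j$ or
$C_{j-1}$. Replacing $C$ by $B$ there costs $O(\h e_j+\h e_{j-1})$. By
Lemma~\ref{calc}(a), what remains is $\h^2$ times the quantization of the
last two terms of \eqref{criccati}, up to $O(\epsilon^3)$. Subtracting the
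two Riccati equations gives \eqref{E1}. Likewise \eqref{E2} is the
difference of \eqref{constraints} and \eqref{cconstraints}.
\end{proof}

\section{The limit of the quotient inner products}

In this section $H_k=A_k^\h$ has the quotient inner product, so we may
identify it with the orthogonal complement of the relations in
$V^{\otimes k}$. Let $x_{ab}[r]$ be the compression to $H_k$ of the matrix
unit $z_az_b^*$ acting on the $r$th tensor factor. If $R_a$ denotes right
multiplication by $z_a$, then
\[
x_{ab}[1]=L_aL_b^*,\qquad x_{ab}[k]=R_aR_b^*.
\]

\begin{theorem}\label{main}
Let $0<t<T$, and let $\h\to0$ and $k\h\to t$. Then
$\dim A_k^\h=\dim A_k^0$ for small $\h$, and the quotient inner products on
$A_k^\h$ have classical limit $F_t$. The formulas \eqref{BT} hold on
$A_k^\h$ with $F=F_t$, and
\begin{equation}\label{sites}
\max_{1\le r\le k}\big\|\,x_{ab}[r]-\Op(x_{ab}\circ\varphi_{r\h})\big\|\to0.
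\end{equation}
In particular the operators $L_aL_b^*$ converge to an $I$-holomorphic
embedding of $M$ in projective space, and the operators $R_aR_b^*$ converge
to a $J_t$-holomorphic one.
\end{theorem}

We use the notation of Lemma~\ref{error} with $\epsilon=1/k$. By
\eqref{Pi}, the operator $B_k$ extends continuously to $\h=0$, where it
equals $\Op(\Pi)/k$. We begin with this case, which is a consequence of
known results.

\begin{lemma}\label{base}
For $\h=0$ we have $e_k=o(1/k)$.
\end{lemma}
\begin{proof}
In large degrees $A^0$ agrees with the Hardy space of $S$. By~\cite{BdMS},
the Szeg\H o kernel is an oscillatory integral with phase
$i\tau(1-\IP{z,w})$, $\tau>0$. We use the following standard facts
\cite{BdMG,Ch}.
\begin{itemize}
\item An operator on the Hardy space whose kernel is an oscillatory
integral with this phase and a classical amplitude is a Toeplitz operator.
It is elliptic if its leading amplitude does not vanish on the diagonal.
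\item Toeplitz operators form an algebra which contains parametrices of its
elliptic elements. Principal symbols multiply, and the symbol of a
commutator is given by the Poisson bracket of the cone
$(S\times\mathbb R_+,d(s\theta))$.
\item A circle-invariant Toeplitz operator of order zero with symbol $f$
has norm at most $\sup|f|+o(1)$ in degree $k$.
\end{itemize}

The reproducing kernel of the quotient inner product on $A_k^0$ is
$\IP{z,w}^k$. So this inner product is
$\binom{k+n}n\IP{G^{-1}\cdot,\cdot}_{L^2(S)}$, where $G$ has kernel
$(1-\IP{z,w})^{-n-1}$. By the first fact $G$ is an elliptic Toeplitz
operator; compare~\cite{EE}. It follows that $L_a^*$ is a Toeplitz operator
of order zero with symbol $\bar z_a$. Hence $C$ has order $-1$, and its
symbol is the bracket of $\bar z_a$ with $z_b$, namely $\Pi/s$.

For a polynomial $q$ in the $x_{ab}$, the norms of $kC_k-q(x)$ and of
$\Op(\Pi)-q(x)$ are therefore both at most $\sup|\Pi-q|+o(1)$. Now let $q$
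approximate $\Pi$ uniformly.
\end{proof}

An error made in bounded degree must become $o(\h)$ by degree $t/\h$, so
errors have to decay faster than $1/k$. The term $BE+EB$ in \eqref{E1} damps
them at the rate $2/k$, but only along the image of $\Pi$. The constraints
\eqref{E2} will show that an extremal error lies almost in this image.

\begin{prop}\label{decay}
Let $t<T$. There are constants $K,k_0,\h_0$ such that $e_k\le Kk^{-3/2}$
whenever $\h\le\h_0$, $k\ge k_0$ and $k\h\le t$.
\end{prop}
\begin{proof}
We prove by induction that
\[
e_k\le b_k:=\eta\,k_0^{1/2}k^{-3/2}e^{\Lambda\h k},
\qquad \eta=10^{-2}e^{-\Lambda t}.
\]
We shall choose $\Lambda$ first, then $k_0$ large, then $\h_0$ small. The
implied constants below do not depend on these choices. Note that
\begin{equation}\label{bk}
b_k\le\frac1{100k},\qquad \frac1{k^2}\le\frac{b_k}{\eta k_0}.
\end{equation}
For $k_0\le k\le k_0+d$ the claim follows from Lemma~\ref{base}, since by
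flatness everything is continuous at $\h=0$ in bounded degree.

Assume the claim below $k$. Then $\delta_k=O(1/k)$, and so $C_k=O(1/k)$ by
Lemma~\ref{gap}. Thus Lemma~\ref{error} applies, and gives
$E_k=\Phi(E_{k-1})+O((e_k+e_{k-1})/k+k^{-3})$. For large $k_0$ we conclude
that
\begin{equation}\label{crude}
e_k\le2b_k,\qquad E_k=\Phi(E_{k-1})+O(b_k/k).
\end{equation}

Suppose that $e_k>b_k$. Choose a unit vector $\xi\in V\otimes H_k$ with
$E_k\xi=\lambda\xi$ and $|\lambda|=e_k$. Then $\zeta=(L_c^*\xi)_c$ is a unit
vector in a sum of copies of $V\otimes H_{k-1}$. By \eqref{crude},
\[
\IP{E_{k-1}\zeta,\zeta}=\lambda(1+O(1/k)),\qquad
\|E_{k-1}\|\le b_{k-1}\le(1+2/k)|\lambda|.
\]
Expanding the square, we find
$\|(E_{k-1}-\lambda)\zeta\|=O(|\lambda|k^{-1/2})$. Apply \eqref{E2} to $\xi$
and divide by $\lambda$. Using \eqref{bk}, we see that the vectors
\[
\sum_aL_a\xi_a,\qquad
\sum_{a,b}\overline{f^{ab}}(L_a^*\xi_b+L_b^*\xi_a)
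\]
have norm $O(k_0^{-1/2}+(\eta k_0)^{-1})$.

Denote this collection of vectors by $\Gamma\xi$. By \eqref{kernel}, the
symbol of $\Gamma^*\Gamma$ has the image of $\Pi$ as its kernel. So
$\Op(1-\Pi)=\Op(w)\Gamma^*\Gamma+O(1/k)$ for a smooth matrix function $w$.
For large $k_0$ it follows that $\IP{\Op(\Pi)\xi,\xi}\ge0.9$, and then
\eqref{Pi} gives
\[
\IP{B_k\xi,\xi}\ge0.9/k-O(\h).
\]
Now pair \eqref{E1} with $\xi$:
\[
|\lambda|\big(1+2\IP{B_k\xi,\xi}+\lambda\big)\le b_{k-1}+O(\h b_k+k^{-3}).
\]
Use $b_k<|\lambda|\le2b_k$ and \eqref{bk}. For large $k_0$ and small
$\h_0$ we obtain
\[
1+\frac{1.7}k-K'\h\ \le\ \frac{b_{k-1}}{b_k}\ \le\
1+\frac{1.6}k-\frac{\Lambda\h}2,
\]
with $K'$ independent of our choices. For $\Lambda=2K'$ this is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{decay} with a slightly larger $t$. For each fixed
$j\in\mathbb Z$ it gives $C_{k+j}=\h\Op(\kappa(F_t))+o(\h)$. Substituting in
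\eqref{xx}, and using $\br{z_a,z_b}=p_{ab}$, we obtain the commutation
relation in Definition~\ref{limit}.

For the dimensions, suppose that the subspaces $H_l\subset V^{\otimes l}$,
$l\le j$, depend continuously on the parameter in $[0,\h]$. Then so does
$D$. By Lemma~\ref{gap} its rank is constant, so $H_{j+1}$ is continuous
too. Flatness starts this induction. In particular the spaces $H_j$ are
nonzero, and \eqref{BT} follows from Proposition~\ref{necessary}.

To prove \eqref{sites}, observe that $x[r+1]$ on $H_j$ is the image under
$\Phi$ of $x[r]$ on $H_{j-1}$. On the other hand, Lemma~\ref{calc}(b) gives
\[
\Phi\big(\Op(x\circ\varphi_u)\big)=\Op(x\circ\varphi_{u+\h})+O(j^{-2})
\quad\text{on }H_j.
\]
Fix a large $k_1$ and let $l=\max(k-r+1,k_1)$. Then $x[r]$ on $H_k$ is the
image under $\Phi^{k-l}$ of $x[r-k+l]$ on $H_l$. If $l>k_1$, the latter
operator is $x[1]$. If $l=k_1$, it is $x[1]+o(1)$, since at $\h=0$ the space
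$H_l$ consists of symmetric tensors. In both cases it equals
$\Op(x)+O(1/k_1)+o(1)$. As $\Phi$ is a contraction, summing the errors gives
\[
x[r]=\Op(x\circ\varphi_{(k-l)\h})+O(1/k_1)+o(1).
\]
Since $|k-l-r|\le k_1$, we finish by letting $\h\to0$ and then
$k_1\to\infty$.
\end{proof}

If $T<\infty$, then $F_t^{-1}$ is unbounded as $t\to T$. So the estimate
$C_k=O(1/k)$ cannot hold uniformly on the whole range $k\h\le T$.

\section{Quantization of a generalized K\"ahler class}

The \emph{generalized K\"ahler class} of a structure $F$ is its smooth path
component among the generalized K\"ahler structures with the same $I$,
$\sigma$ and $[F]$. By~\cite[Proposition 2.17]{ASU}, each member of the
class is reached from $F$ along a path of generalized K\"ahler structures
with $\dot F=-\frac12d(J^*du)$, for some smooth path of functions $u$ on $M$.
Since $J^*=I^*+FQ$, this is equation \eqref{flow} with $\psi=u$.

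\begin{theorem}\label{tian}
Let $F(\tau)$, $0\le\tau\le1$, be symplectic forms evolving by \eqref{flow}
for a smooth path of potentials, with $F(0)=F_s$ for some $0<s<T$. Write
$[F(1)]=t[\omega]$. Then there are degrees $k(\h)$ with $\h k(\h)\to t$, and
inner products on $A^\h_{k(\h)}$, whose classical limit is $F(1)$.

In particular, if $t<T$ and $F_t$ is generalized K\"ahler, then every
structure in its generalized K\"ahler class is a classical limit of inner
products on the graded pieces of $A^\h$.
\end{theorem}

We construct these inner products by moving up and down in degree, changing
the inner product on $V$ as we go. The first step does not require
positivity of $F$.

\begin{prop}\label{propagate}
Let $F(s)$, $0\le s\le t$, be symplectic solutions evolving by \eqref{flow}
with $\psi=\psi_0$. Suppose a family of ladders, defined for $j\le t/\h+1$,
has classical limit $F(0)$. Then for some $j_0$,
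\begin{equation}\label{good}
C_j=\h\,\Op\big(\kappa(F(j\h))\big)+o(\h)
\quad\text{uniformly for }j_0\le j\le t/\h.
\end{equation}
\end{prop}
\begin{proof}
First fix a large $j$. Lemma~\ref{error} applies with $\epsilon=\h$.
Subtracting from \eqref{xx} the same identity for $\br{\ ,\ }$, and using the
hypothesis, we get
\[
L_aE_{bc}L_e^*-L_cE_{ea}L_b^*=o(\h).
\]
Multiply on the left by $L_b$ and sum over $b$. The first term becomes
$O(\h^2)$ by \eqref{E2}, so $L_c\Phi(E_{ea})=o(\h)$. Since
$\sum L_c^*L_c=1+O(\h)$, this gives $\Phi(E)=o(\h)$. By \eqref{E1} we
conclude that $e_j=o(\h)$ for every large fixed $j$.

Now continue inductively. As long as the preceding $d$ errors are at most
$\h$, Lemma~\ref{gap} gives $C_j=O(\h)$. Then \eqref{E1} gives
$e_j\le(1+K\h)e_{j-1}+K\h^3$. Iterating at most $t/\h$ times, we find that
$e_j$ remains $o(\h)$.
\end{proof}

An inner product on $A_k^\h$ also generates a \emph{descending ladder}. We
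define $\|u\|^2=\sum\|z_au\|^2$ successively in degrees $k-1,k-2,\dots$, and
take $H_j=A^\h_{k-j}$ with the operators $L_a^*$ in place of $L_a$. These
satisfy the relations of the conjugate opposite algebra, which is again a
flat family. For that family $(I,\sigma,Q,\omega,X)$ is replaced by
$(-I,\bar\sigma,-Q,-\omega,-X)$. So the solutions of \eqref{brane} are
unchanged, while \eqref{flow} runs backwards.

This construction gives a ladder provided that
\begin{equation}\label{dual}
0\to A^\h_{l-1}\to V^*\otimes A^\h_l\to\RR_\h^*\otimes A^\h_{l+1}
\end{equation}
is exact in the degrees concerned. Here the maps are $u\mapsto(z_bu)_b$ and
$(v_b)\mapsto(\sum f^{ab}z_av_b)_f$. The sequence is a complex, and its
symbol sequence is exact. If the degrees near $l$ carry \emph{any} ladder
with $C=O(\h)$, its Laplacians are therefore positive and it is exact. Thus
we may descend through all degrees which such a ladder has already crossed.

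\begin{lemma}\label{switch}
Suppose the degrees near $k=k(\h)$ carry an ascending or descending ladder
on which $C=\h\Op(\kappa(F))+o(\h)$ in degree $k+j$, for each fixed
$j\in\mathbb Z$. Keep the inner product on $A_k^\h$ and choose any new inner
product on $V$. Then the new ascending and descending ladders generated
from $A_k^\h$ both have classical limit $F$.
\end{lemma}
\begin{proof}
Enlarge the polynomial expressions in the old $L_a,L_a^*$ by repeatedly
allowing inverses of expressions of degree zero with positive symbol. If
$w=\Op(f)+O(\h)$ with $f>0$, then $w^{-1}=\Op(1/f)+O(\h)$. So an expression
in this larger class is still $O(\h)$ if its symbol vanishes. By the
Leibniz rule and the identity $[U,w^{-1}]=-w^{-1}[U,w]w^{-1}$, two such
expressions of degree zero, with symbols $f$ and $f'$, have commutator
$i\h\Op\{f,f'\}+o(\h)$.

Let $z'_a$ be a new orthonormal basis, let $L_a'$ be multiplication by
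$z_a'$, and put $\rho=\sum|z_a'|^2$ on $S$. The new inner product in degree
$k+j$ is $\IP{w_j\cdot,\cdot}$, where $w_0=1$ and
\[
w_{j+1}=\Big(\sum_aL_a'w_j^{-1}L_a'^*\Big)^{-1}
\quad\text{or}\quad
w_{j-1}=\sum_aL_a'^*w_jL_a',
\]
according as we ascend or descend. Each $w_j$ belongs to the larger class
and has symbol $\rho^{-j}$. Hence the old and new norms are uniformly
equivalent for fixed $j$.

The new adjoint of $L_a'$ is $w_j^{-1}L_a'^*w_{j+1}$, with symbol
$\bar z_a'/\rho$. It follows that the new $C$ has zero symbol, and so is
$O(\h)$. It also follows that the new $x_{ab}$ have the new coordinate
functions on $M$ as their symbols, and so they have the required
commutators. Finally, the old and new maps $\Op$ agree up to $o(1)$, as we
see by approximating by polynomials in the new coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tian}]
For an inner product $h$ on $V$, let $\psi_h=\log|z|_h^2$. Suppose first
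that the path of potentials is piecewise constant, each value being a
multiple of some $\psi_h$. After reparametrizing time, the values are
$\pm\psi_h$.

Start with the quotient inner products in degree $\lfloor s/\h\rfloor$.
They satisfy the hypothesis of Lemma~\ref{switch} by
Proposition~\ref{decay}. For a time interval of length $\ell$ with
potential $\pm\psi_h$, ascend or descend $\lfloor\ell/\h\rfloor$ steps using
$h$. Lemma~\ref{switch} and Proposition~\ref{propagate} show that
\eqref{good} holds along this ladder. Nondegeneracy is an open condition, so
the estimate persists for a slightly longer time, and we may switch again.

The class of $F(\tau)$ is a multiple of $[\omega]$ which never vanishes,
and hence stays positive. So all descents take place in degrees already
crossed, where \eqref{dual} is exact. The spaces stay nonzero because
$\sum L_a^*L_a=1+O(\h)$. A last switch, to the original inner product on
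$V$, proves the theorem in this case.

For the general case, note that the differences $\psi_h-\psi_0$ span a dense
subspace of $C^\infty(M,\mathbb R)$. Indeed, they include the functions
$\log(1+\varepsilon\IP{\xi,x})$ for small $\varepsilon$. A distribution
annihilating these annihilates every positive power of $\IP{\xi,x}$. Since
$\tr\,x=1$, it then annihilates every polynomial, and so it vanishes.

We may therefore approximate the given path by sums
$\sum_{r=1}^Na_r(\tau)\psi_{h_r}$ with piecewise constant coefficients. We
then replace each sum by a path which cycles rapidly through the potentials
$Na_r\psi_{h_r}$. By the Lie--Trotter formula, the flows of the
corresponding vector fields converge in $C^\infty$, uniformly in time. The
solution of \eqref{flow} is a pullback of $F(0)$ plus a time integral of
pullbacks of $\omega_\psi$ by these flows, so it converges in the same sense.
In particular the approximating paths are eventually symplectic.

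Their endpoints $F^{(i)}\to F(1)$ are classical limits by the first case.
The threshold for $j$ in Definition~\ref{limit}, and the index $j_0$ in
\eqref{good}, depend only on $d$ and not on $i$. Moreover
$\limsup_{\h\to0}\|C_j\|/\h\le\sup|\kappa(F^{(i)})|$, which is bounded in
$i$. So it suffices to let $i=i(\h)$ tend to infinity slowly enough.
\end{proof}

\section{Sklyanin algebras and the zero locus}

\begin{example}
The Sklyanin algebras with three generators and relations
\[
[z_a,z_{a+1}]=\h\,(\alpha z_az_{a+1}+\beta z_{a+2}^2),\qquad a\in\mathbb Z/3,
\]
form a flat family~\cite{ATV}. The Poisson structure on $\mathbb CP^2$
vanishes on the cubic $3\alpha z_0z_1z_2+\beta(z_0^3+z_1^3+z_2^3)=0$. By
Theorem~\ref{main}, their classical limits are Hitchin's bi-Hermitian
deformations~\cite{H} of the Fubini--Study metric.
\end{example}

Flat families also exist for every Poisson Fano manifold, polarized by a
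high power of the anticanonical bundle. We recall why, although our proofs
do not use this. The vanishing of higher cohomology allows Kontsevich's
quantization~\cite{Ko} to be applied to the coordinate ring, giving a formal
family. The ring is Koszul, so flatness is an algebraic condition in degree
three~\cite[Chapter 6]{PP}. Artin approximation then gives a convergent
family with the same Poisson bracket.

We can now return to the question in~\cite[\S8]{G}. On the zero locus of
$\sigma$ the flow $\varphi$ is holomorphic. For a Sklyanin algebra, the
point modules give exact product vectors in $A_k^\h\subset V^{\otimes k}$,
whose factors run along an orbit of a translation of the cubic. They span
the twisted homogeneous coordinate ring of the curve, which has linear
growth. Away from the curve there are still approximate vectors of this
kind.

\begin{corollary}
In the situation of Theorem~\ref{main}, for every $q\in M$ there are unit
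vectors in $A_k^\h\subset V^{\otimes k}$ whose reduced state on the $r$th
tensor factor differs by $o(1)$, uniformly in $r$, from the pure state
given by the point $\varphi_{r\h}(q)$.
\end{corollary}
\begin{proof}
Choose $f>0$ with a unique maximum at $q$, and take a top eigenvector of
$\Op(f)$. Its eigenvalue tends to $f(q)$ by \eqref{BT}. Hence the
expectation values of the operators $\Op(f')$ converge to $f'(q)$,
uniformly for $f'$ in compact subsets of $C^\infty(M)$. Now apply
\eqref{sites}.
\end{proof}

By the trace formula in \eqref{BT}, the states of $A_k^\h$ are distributed
over these flow lines according to the volume form $F_t^n$. This accounts
for the quadratic growth which cannot be seen from the curve.

Three questions remain outside our results. We have started from the ring,
and have not constructed it from the metric. We have treated graded
algebras, for which $I$ and $J$ are biholomorphic, whereas other pairs
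should correspond to $\mathbb Z$-algebras. Finally, we do not know whether
the generalized K\"ahler structures with given $I$, $\sigma$ and $[F]$ form
a single class; see~\cite{St} for the Calabi--Yau case. If there are other
classes, Theorem~\ref{tian} reaches only those joined to the flow
construction by \eqref{flow} through symplectic forms.

\end{document}
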